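\documentclass[11pt]{article}
\usepackage[round]{natbib}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[title]{appendix}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{assumption}{Assumption}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\def\bs{\boldsymbol}
\newcommand{\tp}{^{\top}}
\newcommand{\bth}{\bs{\theta}}
\newcommand{\bb}{\bs{\beta}}
\newcommand{\bD}{\bs{\Delta}}
\newcommand{\bX}{\bs{X}}
\newcommand{\bx}{\bs{x}}
\newcommand{\bt}{\bs{t}}
\newcommand{\bI}{\bs{\mathcal{I}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}

\title{\textbf{Estimating Censored Duration Models with Unobserved Heterogeneity: Limit Theory for the Heckman--Singer Estimator}}
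\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nonparametric maximum likelihood estimator of \citet{hs84} is a standard way to control for unobserved heterogeneity in duration models, but its limiting distribution has remained unknown. This paper derives it for mixed proportional hazard models with a parametric baseline, bounded heterogeneity, and finite follow-up. Censoring may depend on the covariates. When the heterogeneity distribution has infinite support, the estimator of the structural parameters is asymptotically normal and locally asymptotically minimax, and the profile likelihood ratio statistic is asymptotically chi-squared. These conclusions hold even in the Weibull model, whose semiparametric information matrix is singular. With continuous heterogeneity, the error in the Weibull shape parameter has exact order $\log n/(\sqrt{n}\log\log n)$ and an explicit asymptotic variance. When the support is finite, the estimator is $\sqrt n$-consistent, its limit is given by a projection on a cone, and for the Weibull shape parameter this limit is not normal. The proofs extend the moment reparameterization used by \citet{kmst26} from two moments to a number of moments that grows with the sample size.
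\end{abstract}

\section{Introduction}

Mixed proportional hazard models are used throughout economics to separate duration dependence from unobserved heterogeneity; see \citet{vdb01} for a survey. Because the estimates are sensitive to the assumed heterogeneity distribution, \citet{hs84} propose to maximize the likelihood over that distribution nonparametrically. In practice, support points are added until the likelihood stops increasing.

Building on \citet{kw56}, \citet{hs84} prove that this estimator is consistent. To our knowledge, neither its rate of convergence nor its limiting distribution has been obtained since, and evidence on its sampling behavior comes from simulations \citep{bm00,grz07}. Distribution theory exists for other estimators \citep{honore90,horowitz99,bcr07,hw14}. For the Weibull model, \citet{hahn94} shows that the semiparametric information matrix is singular, and \citet{ishwaran96} obtains optimal rates, polynomially slower than $n^{-1/2}$, under a moment bound on the heterogeneity. \citet{rw03} show that the singularity is tied to the behavior of the baseline hazard near zero.

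Three features of the problem obstruct the usual arguments. First, the estimated heterogeneity distribution is discrete and lies on the boundary of the parameter space, so the likelihood equations hold only in a random set of directions. Second, the number of support points is random and may diverge. Third, the profile likelihood theory of \citet{mv00} requires a nonsingular efficient information matrix, which the Weibull model does not have.

This paper derives the limiting distribution of the Heckman--Singer estimator. Our starting point is the analysis in \citet{kmst26}, who test homogeneity against two types in a censored Weibull model, building on \citet{rcbr00}, \citet{andrews99}, and \citet{lcm09}. They replace the locations of the two types with the mean and the variance of the heterogeneity. The log-likelihood is approximately quadratic in these coordinates, the variance dominates all terms of higher order, and the constraint on the variance is separated from the other parameters by orthogonalization. We show that this structure is present at every heterogeneity distribution. There is a deterministic integer $m_n$ such that the moments of order somewhat below $m_n$ act as unrestricted parameters and those of order somewhat above $m_n$ are negligible. The constraints affect only a narrow band of moments in between. When $m_n$ diverges, this band is asymptotically orthogonal to the structural parameters.

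We obtain four results. First, if the heterogeneity distribution has infinite support, the estimator is asymptotically normal and no estimator has smaller local asymptotic minimax risk. The distribution need not have a density. Second, in the same case, the profile likelihood ratio statistic is asymptotically chi-squared, so confidence sets can be formed without knowing the rate of convergence. Third, we compute the rate and the variance for the Weibull model and for log-linear hazards such as the piecewise constant specification. Fourth, if the support is finite, the estimator converges at the rate $n^{-1/2}$ to a limit defined by a cone. For the Weibull shape parameter this limit is not normal.

Several related results are available for other mixture models. \citet{vdv96} proves efficiency of the maximum likelihood estimator in certain semiparametric mixtures with a special structure and positive information. \citet{cp15} obtain chi-squared limits for sieve statistics even when the parameter is not $\sqrt n$-estimable; there the sieve dimension is chosen by the researcher, whereas the Heckman--Singer estimator has no such tuning parameter. Our result for finite support is close in spirit to \citet{agm09}, \citet{zv26}, and \citet{lprh26}, who study likelihood ratios and estimators at finitely supported mixing distributions. The use of squared polynomials to count support points and to control higher moments comes from \citet{lindsay89} and \citet{wy20}, and our first-order conditions are of the type in \citet{lindsay83}.

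Our results have two limitations. The heterogeneity must be bounded by a known constant, although the normal limits do not depend on that constant, and follow-up must be finite. Gamma heterogeneity and uncensored samples are therefore not covered.

Section \ref{sec:model} describes the model and the estimator, and Section \ref{sec:theory} presents the general theory. Section \ref{sec:examples} specializes it to Weibull and log-linear hazards, and Section \ref{sec:conclusion} closes the paper. The assumptions are in Appendix \ref{app:assumptions}, the proofs of the propositions in Appendix \ref{app:proofs}, and supporting lemmas in Appendix \ref{app:aux}.

Vectors and matrices are set in boldface, and a star marks a true value. For a vector, $\|\cdot\|$ is the Euclidean norm. For random variables, $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ refer to $L^2$ under the true distribution. For a function $\xi$ of one observation, $\nu_n\xi:=n^{-1/2}\sum_{i=1}^n(\xi_i-E\xi)$. The letters $c$ and $K$ denote positive constants that do not depend on $n$ and may change from line to line.

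\section{Mixed proportional hazard model with censoring}\label{sec:model}

Let $T$ be a duration and $\bX$ a vector of covariates. The unobserved heterogeneity $V\ge0$ is independent of $\bX$ and has distribution $G$. Given $(\bX,V)$, the hazard of $T$ at time $y$ is $V\lambda_{\bth}(y,\bX)$, where $\bth\in\Theta\subset\mathbb R^d$. Any multiplicative constant is absorbed in $V$. Define
\[
\Lambda_{\bth}(y,\bx):=\int_0^y\lambda_{\bth}(z,\bx)\,dz,\qquad S_G(u):=\int e^{-vu}\,dG(v),
\]
so that $\Pr(T>y\mid\bX)=S_G(\Lambda_{\bth}(y,\bX))$.

The censoring time $C$ is independent of $T$ given $\bX$, and its conditional distribution is not modeled. We observe $n$ independent copies of $(Y,D,\bX)$, where $Y:=\min\{T,C\}$ and $D$ is the indicator of $T\le C$. Put $U_{\bth}:=\Lambda_{\bth}(Y,\bX)$. Up to terms that do not involve $(\bth,G)$, the log-density of one observation is
\[
\ell(\bth,G):=D\log\{-\lambda_{\bth}(Y,\bX)S_G'(U_{\bth})\}+(1-D)\log S_G(U_{\bth}).
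\]
Let $L_n(\bth,G)$ be the sum of $\ell(\bth,G)$ over the sample, and let $\cG$ be the set of all distributions on a fixed interval $[0,b]$. The \textit{Heckman--Singer estimator} $(\widehat{\bth},\widehat G)$ is any maximizer of $L_n$ over $\Theta\times\cG$. The profile log-likelihood is $PL_n(\bth):=\max_{G\in\cG}L_n(\bth,G)$.

We write $S^*:=S_{G^*}$, $f^*:=-S^{*\prime}$, $U:=U_{\bth^*}$, and $L_n^*:=L_n(\bth^*,G^*)$. Censoring enters through the potential exposure $R:=\Lambda_{\bth^*}(C,\bX)$. Let $H(u):=\Pr(R\ge u)$, and let $\tau<\infty$ be the essential supremum of $R$.

\section{Asymptotic distribution of the Heckman--Singer estimator}\label{sec:theory}

\subsection{Moments of the heterogeneity as parameters}

For $G\in\cG$, define
\[
g_G(u):=S_G(u)-S^*(u)=\sum_{i\ge1}\frac{(-u)^i}{i!}\int v^i\,d(G-G^*)(v).
\]
The score for $\bth$ is $\bs s:=\nabla_{\bth}\ell(\bth^*,G^*)$. The score for a perturbation $g$ of $S^*$ with $g(0)=0$ is the mean-zero variable
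\[
Bg:=D\frac{g'(U)}{S^{*\prime}(U)}+(1-D)\frac{g(U)}{S^*(U)}.
\]
Let $\cP_j$ be the space of polynomials of degree at most $j$ that vanish at zero. Then $\cN_j:=B\cP_j$ is the span of the scores for the first $j$ moments of $V$. Let $\widetilde{\bs s}_j$ be the residual from projecting $\bs s$ on $\cN_j$, and define
\[
\bI_j:=E[\widetilde{\bs s}_j\widetilde{\bs s}_j\tp].
\]
This is the information about $\bth$ when $j$ moments are unknown. It decreases in $j$.

When $G^*$ is a point mass at $v^*$, the coordinate that dominates the higher moments is $\int(v-v^*)^2dG$. For a general $G^*$, this role is played by $\int\pi^2dG$ for a suitable polynomial $\pi$. Define
\[
\eta_k:=\min_{v_1,\ldots,v_k\in[0,b]}\int\prod_{i=1}^k(v-v_i)^2\,dG^*(v),\qquad \sigma_j:=\frac{(\tau/4)^j}{j!}.
\]
The quantity $\eta_k$ measures how far $G^*$ is from having $k$ support points, and $\sigma_j$ measures how strongly the $j$th moment affects the data. The \textit{effective number of moments} is
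\[
m_n:=2\min\{k\ge1:\sigma_{2k}\eta_k\le n^{-1/2}\}.
\]
We have $m_n\to\infty$ exactly when $G^*$ has infinite support. Because $\eta_k\le b^{2k}$, we always have $m_n\le\log n$ for large $n$. By P\'olya's inequality, the set where a monic polynomial of degree $k$ is at most $\epsilon^k$ in modulus has length at most $4\epsilon$. Thus, if $G^*$ has a nonzero absolutely continuous part, then $\eta_k\ge c^k$, and Stirling's formula gives
\begin{equation}\label{eq:mn}
m_n\sim\frac{\log n}{2\log\log n}.
\end{equation}

\subsection{Infinitely many types}

Write $m=m_n$, and define
\[
\bt_n(\bth):=(n\bI_m)^{1/2}(\bth-\bth^*),\qquad \bs W_n:=\bI_m^{-1/2}\nu_n\widetilde{\bs s}_m .
\]
The next proposition is our main result. Assumption \ref{a:reg} in Appendix \ref{app:assumptions} contains smoothness and identification conditions. Assumption \ref{a:info} allows $\bI_j$ to approach a singular matrix, provided that it does so gradually. Section \ref{sec:examples} derives it from primitive conditions.

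\begin{proposition}\label{p:main}
Let Assumptions \ref{a:reg} and \ref{a:info} hold, and let $G^*$ have infinite support.

(a) Uniformly over $\bth$ such that $\bt=\bt_n(\bth)$ satisfies $\|\bt\|\le m$,
\[
2\{PL_n(\bth)-PL_n(\bth^*)\}=2\bt\tp\bs W_n-\|\bt\|^2+o_p(1)(1+\|\bt\|)^2 .
\]

(b) $\bt_n(\widehat{\bth})=\bs W_n+o_p(1)\to_dN(\bs 0,\bs I_d)$. If $\Theta_0\subset\Theta$ is defined by $q$ linearly independent linear restrictions that $\bth^*$ satisfies, then
\[
2\Big\{PL_n(\widehat{\bth})-\max_{\bth\in\Theta_0}PL_n(\bth)\Big\}\to_d\chi^2_q .
\]

(c) Fix $\bs a\ne\bs 0$, and put $\varsigma_n^2:=\bs a\tp\bI_m^{-1}\bs a/n$. There are parameter values $(\bth_{n,z},G_{n,z})$, $z\in\mathbb R$, that converge to $(\bth^*,G^*)$ and under which $\bs a\tp(\widehat{\bth}-\bth_{n,z})/\varsigma_n\to_dN(0,1)$. For every estimator $\widetilde{\bth}$ and every bounded, continuous, nondecreasing loss function $\mathcal L\geq 0$,
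\[
\sup_{F\subset\mathbb R\ \mathrm{finite}}\ \liminf_{n\to\infty}\ \max_{z\in F}\ E_{n,z}\mathcal L\big(|\bs a\tp(\widetilde{\bth}-\bth_{n,z})|/\varsigma_n\big)\ge E\mathcal L(|N(0,1)|).
\]
\end{proposition}

Thus the estimator behaves like the maximum likelihood estimator in a model with $m_n$ unknown moments, although $m_n$ is never computed.

\subsection{Finitely many types}

When $G^*$ has finite support, $m_n$ stays bounded and the constraints remain relevant in the limit. Let $\cK$ be the closure in $C^1[0,\tau]$ of the convex cone $\{zg_G:z\ge0,\ G\in\cG\}$. Let $Z$ be a centered Gaussian process with $E[Z(\xi)Z(\xi')]=\langle\xi,\xi'\rangle$.

\begin{proposition}\label{p:finite}
Let Assumptions \ref{a:reg} and \ref{a:info} hold, and let $G^*$ have finite support. Then $\sqrt n(\widehat{\bth}-\bth^*)\to_d\bD^\circ$, where $(\bD^\circ,g^\circ)$ is the unique maximizer over $\mathbb R^d\times\cK$ of
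\[
2Z(\bD\tp\bs s+Bg)-\|\bD\tp\bs s+Bg\|^2 .
\]
\end{proposition}

\section{Two specifications of the hazard}\label{sec:examples}

Let $\kappa:=f^*/S^*$. For a function $\bs\phi(u,\bx)$, define $\overline{\bs\phi}(u):=E[\bs\phi(u,\bX)\mid R\ge u]$ and
\[
\bs\Sigma(\bs\phi):=E\int_0^R\{\bs\phi(u,\bX)-\overline{\bs\phi}(u)\}\{\bs\phi(u,\bX)-\overline{\bs\phi}(u)\}\tp f^*(u)\,du .
\]

\subsection{Weibull hazard}

Let $\lambda_{\bth}(y,\bx)=\gamma y^{\gamma-1}\exp(\bx\tp\bb)$ and $\bth=(\gamma,\bb\tp)\tp$. Put $\mu:=E[V]$, $\chi(u):=1+u\kappa'(u)/\kappa(u)$, and $\bs\Sigma_W:=\bs\Sigma(\chi(u)\bx)$.

\begin{proposition}\label{p:weibull}
Assumption \ref{a:weibull} implies Assumptions \ref{a:reg} and \ref{a:info}, and the following statements hold under it.

(a) If $G^*$ has infinite support, then
\[
\frac{\sqrt{n\mu\tau}}{m_n}\,\frac{\widehat\gamma-\gamma^*}{\gamma^*}\to_dN(0,1),\qquad
\sqrt n\Big(\frac{\widehat{\bb}}{\widehat\gamma}-\frac{\bb^*}{\gamma^*}\Big)\to_dN\big(\bs 0,(\gamma^{*})^{-2}\bs\Sigma_W^{-1}\big)
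\]
jointly, and the two limits are independent.

(b) If $G^*$ has finite support contained in $(0,b)$, then $\sqrt n(\widehat\gamma-\gamma^*)$ has a limiting distribution that is not normal.
\end{proposition}

When $G^*$ has an absolutely continuous part, \eqref{eq:mn} shows that the asymptotic standard deviation of $\widehat\gamma$ is
\[
\frac{\gamma^*}{2\sqrt{\mu\tau}}\cdot\frac{\log n}{\sqrt n\,\log\log n}.
\]
By Proposition \ref{p:main}(c), neither the rate nor the constant can be improved. Each nonzero element of $\bb^*$ is estimated at the same rate as $\gamma^*$. Proposition \ref{p:main}(b) yields confidence intervals for $\gamma^*$, for the elements of $\bb^*$, and for those of $\bb^*/\gamma^*$.

\subsection{Log-linear hazard}

Let $\lambda_{\bth}(y,\bx)=\exp(\bth\tp\bs z(y,\bx))$ for a known bounded function $\bs z$. This specification includes piecewise constant baselines and externally determined time-varying covariates. With $y$ denoting the solution of $\Lambda_{\bth^*}(y,\bx)=u$, define
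\[
\bs\phi_L(u,\bx):=\bs z(y,\bx)+\frac{\kappa'(u)}{\kappa(u)}\nabla_{\bth}\Lambda_{\bth^*}(y,\bx).
\]

\begin{proposition}\label{p:loglin}
Assumption \ref{a:loglin} implies Assumptions \ref{a:reg} and \ref{a:info}. If it holds and $G^*$ has infinite support, then $\sqrt n(\widehat{\bth}-\bth^*)\to_dN(\bs 0,\bs\Sigma(\bs\phi_L)^{-1})$.
\end{proposition}

\section{Conclusion}\label{sec:conclusion}

The Heckman--Singer estimator has been applied for four decades without a distribution theory. This paper supplies one for bounded heterogeneity and finite follow-up. With infinitely many types, the estimator is asymptotically normal and efficient, and likelihood ratio inference uses chi-squared critical values. In the Weibull model, the singularity of the information matrix costs at most a logarithmic factor. With finitely many types, the rate is parametric but normality can fail.

The limits are pointwise in $G^*$. The normal approximation is driven by $m_n$, which grows slowly, and we have not examined its accuracy in samples of moderate size. Inference that is uniform across the two regimes, and the extension to unbounded heterogeneity, remain open.

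\begin{appendices}
\numberwithin{equation}{section}

\section{Assumptions}\label{app:assumptions}

\begin{assumption}\label{a:reg}
(i) $\Theta$ is compact and convex, $\bth^*$ is an interior point, and $G^*\in\cG$ is not the point mass at zero.
(ii) $\lambda_{\bth}>0$. Almost surely, $U_{\bth}$ and $D\log\lambda_{\bth}(Y,\bX)$ are twice continuously differentiable in $\bth$. Uniformly in $\bth$, $U_{\bth}$ and its first two derivatives are bounded by a constant $\bar\tau\ge\tau$, and the first two derivatives of $D\log\lambda_{\bth}(Y,\bX)$ are bounded by a variable $M\ge1$ with $Ee^{cM}<\infty$.
(iii) $0<\tau<\infty$, and $H(u)\ge c(\tau-u)^a$ on $[0,\tau]$ for some $a\ge0$.
(iv) $\ell(\bth,G)=\ell(\bth^*,G^*)$ almost surely only if $(\bth,G)=(\bth^*,G^*)$.
\end{assumption}

\begin{assumption}\label{a:info}
For all large $j$, the smallest eigenvalue of $\bI_j$ is at least $j^{-K}$, and $\bI_{j'}-(1-j^{-c})\bI_j$ is positive semidefinite whenever $j\le j'\le j+(\log j)^3$.
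\end{assumption}

\begin{assumption}\label{a:weibull}
The hazard is Weibull, $\Theta\subset(0,\infty)\times\mathbb R^{d-1}$, and Assumptions \ref{a:reg}(i) and \ref{a:reg}(iii) hold. $\bX$ is bounded and has a nonsingular variance matrix. $C$ is bounded and $E[C^{-c}]<\infty$.
\end{assumption}

\begin{assumption}\label{a:loglin}
The hazard is log-linear, and Assumptions \ref{a:reg}(i), \ref{a:reg}(iii), and \ref{a:reg}(iv) hold. $C$ and $\bs z$ are bounded, the total variation of $\bs z(\cdot,\bx)$ is bounded uniformly in $\bx$, and $\bs\Sigma(\bs\phi_L)$ is nonsingular.
\end{assumption}

\section{Proofs}\label{app:proofs}

In the appendices, $\|\cdot\|_\infty$ and $\|\cdot\|_2$ are the uniform norm and the Lebesgue $L^2$ norm on $[0,\tau]$. We write $\bD:=\bth-\bth^*$ unless stated otherwise, and
\[
\xi(\bth,G):=\sqrt n(\bD\tp\bs s+Bg_G),\qquad Q_n(\xi):=2\nu_n\xi-\|\xi\|^2 .
\]
Let $T_j$ be the Chebyshev polynomial of degree $j$ for $[0,\tau]$. Since $g_G(0)=0$, we can write $g_G=\sum_{j\ge1}c_j(G)\{T_j-T_j(0)\}$. When $m=m_n\to\infty$, put $\omega:=\lceil(\log m)^2\rceil$ and $m_\pm:=m\pm\omega$. Let $p_G\in\cP_{m_+}$ be the part of this series with $j\le m_+$, and put
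\[
\xi^+(\bth,G):=\sqrt n(\bD\tp\bs s+Bp_G).
\]
The symbol $\varrho$ denotes any deterministic sequence that is $O(m^{-A})$ for every $A$.

\begin{proof}[Proof of Proposition \ref{p:main}]
For a finite-dimensional space $\cN$ of mean-zero variables, let $Z_{\cN}\in\cN$ be the element with $\langle Z_{\cN},\xi\rangle=\nu_n\xi$ for all $\xi\in\cN$. Then $E\|Z_{\cN}\|^2=\dim\cN$. Let $\cD$ be the orthogonal complement of $\cN_{m_-}$ in $\cN_{m_+}$; its dimension is $2\omega$. We abbreviate $Z_{\cN_{m_\pm}}$ to $Z_\pm$.

We first localize the problem. The variables $\xi^+$ lie in a space of dimension $d+m_+$, so $|\nu_n\xi^+|\le O_p(m^{1/2})\|\xi^+\|$. Together with Lemma \ref{l:local}(a), this gives, uniformly in $(\bth,G)$,
\begin{equation}\label{eq:loc}
Q_n(\xi)=Q_n(\xi^+)+O_p(\varrho)(1+\|\xi\|)^2,\qquad Q_n(\xi)\le O_p(m)-\|\xi\|^2/2,
\end{equation}
the second with probability approaching one.

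Suppose that $\|\bt_n(\bth)\|\le m$. Assumption \ref{a:info} gives $\|\xi(\bth,G^*)\|\le m^K$. By Lemma \ref{l:quad}(a) and (b), $PL_n(\bth)\ge L_n(\bth,G^*)\ge L_n^*-m^K$ for all such $\bth$, with probability approaching one. By Lemma \ref{l:quad}(b) and (c) and \eqref{eq:loc}, any $G$ that attains $PL_n(\bth)$ then satisfies $\|\xi(\bth,G)\|\le m^K$. Hence, for a large fixed $A$, it belongs to the compact set
\[
\cG_n:=\{G\in\cG:\sqrt n\|Bg_G\|\le m^A\}.
\]

Next we orthogonalize. With $\bt=\bt_n(\bth)$, write $\sqrt n\bD\tp\bs s=\alpha_{\bt}+\zeta_{\bt}+\psi_{\bt}$, where $\alpha_{\bt}\in\cN_{m_-}$, $\zeta_{\bt}\in\cD$, and $\psi_{\bt}\perp\cN_{m_+}$. These terms are linear in $\bt$. Assumption \ref{a:info} implies
\begin{equation}\label{eq:zeta}
\|\zeta_{\bt}\|^2=n\bD\tp(\bI_{m_-}-\bI_{m_+})\bD\le Km^{-c}\|\bt\|^2,\qquad
\|\psi_{\bt}-\bt\tp\bI_m^{-1/2}\widetilde{\bs s}_m\|\le\|\zeta_{\bt}\|.
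\end{equation}
Let $\beta_-(G)$ and $\beta_{\cD}(G)$ be the projections of $\sqrt nBp_G$ on $\cN_{m_-}$ and $\cD$. Completing the square gives
\begin{equation}\label{eq:split}
Q_n(\xi^+)=\|Z_+\|^2-\|Z_--\alpha_{\bt}-\beta_-(G)\|^2-\|Z_{\cD}-\zeta_{\bt}-\beta_{\cD}(G)\|^2+Q_n(\psi_{\bt}).
\end{equation}
For $z\in\cD$, define $d_n(z):=\min_{G\in\cG_n}\|z-\beta_{\cD}(G)\|$. We claim that, uniformly in $\|\bt\|\le m$,
\begin{equation}\label{eq:profile}
2\{PL_n(\bth)-L_n^*\}=\|Z_+\|^2-d_n(Z_{\cD}-\zeta_{\bt})^2+Q_n(\psi_{\bt})+o_p(1).
\end{equation}
The inequality $\le$ follows from the localization, Lemma \ref{l:quad}(b), \eqref{eq:loc}, and \eqref{eq:split}.

For the reverse inequality, let $G_0\in\cG_n$ attain $d_n(Z_{\cD}-\zeta_{\bt})$. Choose $p\in\cP_{m_-}$ with $\sqrt nBp=Z_--\alpha_{\bt}-\beta_-(G_0)$. This variable has norm at most $m^K$ for all $\|\bt\|\le m$, with probability approaching one. Lemma \ref{l:local}(b) provides $G\in\cG$ with $\sqrt n\|B(g_G-g_{G_0}-p)\|\le\varrho$. By Lemma \ref{l:local}(a),
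\[
\|Z_--\alpha_{\bt}-\beta_-(G)\|+\|\beta_{\cD}(G)-\beta_{\cD}(G_0)\|\le\varrho .
\]
Since $\|\xi(\bth,G)\|\le m^K$, Lemma \ref{l:quad}(a) and (b) apply at $(\bth,G)$. Now \eqref{eq:loc} and \eqref{eq:split} give the inequality $\ge$ in \eqref{eq:profile}.

The function $d_n$ is Lipschitz with constant one, and $d_n(z)\le\|z\|$ because $G^*\in\cG_n$. Therefore
\[
|d_n(Z_{\cD}-\zeta_{\bt})^2-d_n(Z_{\cD})^2|\le2\|Z_{\cD}\|\,\|\zeta_{\bt}\|+\|\zeta_{\bt}\|^2=o_p(1)(1+\|\bt\|)^2,
\]
where we used \eqref{eq:zeta}, $\|Z_{\cD}\|=O_p(\omega^{1/2})$, and $\omega m^{-c}\to0$. By \eqref{eq:zeta} again, $Q_n(\psi_{\bt})=2\bt\tp\bs W_n-\|\bt\|^2+o_p(1)(1+\|\bt\|)^2$. Subtracting \eqref{eq:profile} at $\bt=\bs 0$ proves part (a).

For part (b), \eqref{eq:polynorm} shows that $\|\widetilde{\bs s}_m-\bs s\|\le m^K$ almost surely. Hence $\bI_m^{-1/2}\widetilde{\bs s}_m$ has third absolute moment at most $m^K$, and $\bs W_n\to_dN(\bs 0,\bs I_d)$ by Lyapunov's theorem. Lemma \ref{l:quad} and \eqref{eq:loc} give $\|\xi\|=O_p(m^{1/2})$ at the estimator. Because $\|\psi_{\bt}\|\le\|\xi^+\|$, it follows that $\widehat{\bt}:=\bt_n(\widehat{\bth})=O_p(m^{1/2})$, so part (a) applies to $\widehat{\bt}$. Comparing its value there with the value at $\bt=\bs W_n$ yields
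\[
\|\widehat{\bt}-\bs W_n\|^2\le o_p(1)(1+\|\widehat{\bt}\|)^2+o_p(1).
\]
Thus $\widehat{\bt}=\bs W_n+o_p(1)$. The same argument applies on $\Theta_0$, which corresponds to a deterministic subspace of codimension $q$ in the coordinates $\bt$. The likelihood ratio statistic is therefore the squared distance from $\bs W_n$ to that subspace, plus $o_p(1)$. Every subsequence has a further subsequence along which the subspaces converge, so the limit is $\chi^2_q$.

For part (c), let $\bs e_n$ be the unit vector in the direction of $\bI_m^{-1/2}\bs a$. Define $\bth_{n,z}$ by $\bt_n(\bth_{n,z})=z\bs e_n$, so that $\bs a\tp(\bth_{n,z}-\bth^*)=z\varsigma_n$. Let $G_{n,z}$ be given by Lemma \ref{l:local}(b) with $G_0=G^*$ and $\sqrt nBp=-\alpha_{z\bs e_n}$. Then $\|\xi(\bth_{n,z},G_{n,z})-\psi_{z\bs e_n}\|\to0$, and Lemma \ref{l:quad} gives
\[
L_n(\bth_{n,z},G_{n,z})-L_n^*=z\bs e_n\tp\bs W_n-z^2/2+o_p(1).
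\]
The family is thus locally asymptotically normal. Since $\bs a\tp(\widehat{\bth}-\bth^*)/\varsigma_n=\bs e_n\tp\bs W_n+o_p(1)$, Le Cam's third lemma gives the first claim. The second is the local asymptotic minimax theorem \citep[Theorem 3.11.5]{vw96}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:finite}]
Apply Lemma \ref{l:remainder}(b) with the polynomial whose roots are the support points of $G^*$. It gives $E_j(g)\le K2^{-j}\|g\|_\infty$ for all $j$ and all $g\in\cK$, where $E_j$ is defined in Appendix \ref{app:aux}. The Chebyshev coefficients obey a bound of the same form, so $\{g\in\cK:\|g\|_\infty\le1\}$ is compact in $C^r[0,\tau]$ for every $r$.

In this proof $\bD$ ranges over $\mathbb R^d$. Truncate the Chebyshev series of $g$ at degree $j$, and use Assumption \ref{a:info} and \eqref{eq:polynorm}. We obtain
\[
\|\bD\|+\|g\|_\infty\le j^K\{\|\bD\tp\bs s+Bg\|+2^{-j}\|g\|_\infty\}\qquad(g\in\cK).
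\]
For a large fixed $j$, the last term can be absorbed in the left side. Hence $\cH:=\{\bD\tp\bs s+Bg:\bD\in\mathbb R^d,\ g\in\cK\}$ is a closed convex cone whose unit ball is compact. If $\bD\tp\bs s+Bg=0$ for a difference $g$ of two elements of $\cK$, the same truncation gives $\|\bD\|=O(j^K2^{-j})$ for every $j$, so $\bD=\bs 0$ and $g=0$. Thus $(\bD,g)$ is a well-defined, additive, and continuous function of $\xi\in\cH$.

On the unit ball of $\cH$, $\nu_n\xi$ is a bounded linear combination of $\nu_n\bs s$ plus a series in the variables $\nu_nB\{T_j-T_j(0)\}$. The coefficients of this series are $O(2^{-j})$ and the standard deviations are $O(j^2)$. Therefore $\nu_n$ converges weakly to a continuous version of $Z$ on bounded subsets of $\cH$. By Lemma \ref{l:quad}, $\xi(\widehat{\bth},\widehat G)$ is bounded in probability. The sets $\{\xi(\bth,G):(\bth,G)\in\Theta\times\cG\}$ increase with $n$ by convexity, and their union is dense in $\cH$. By compactness and Lemma \ref{l:quad}, $\xi(\widehat{\bth},\widehat G)$ maximizes $Q_n$ over $\cH$ up to $o_p(1)$. The limit criterion is strictly concave on $\cH$, so the argmax theorem \citep[Theorem 3.2.2]{vw96} completes the proof.
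\end{proof}

The last two proofs use the representation of scores through the hazard. If a parameter moves the log-hazard of $T$ given $\bX$ at the rate $\phi(u,\bX)$, where $u=\Lambda_{\bth^*}(y,\bX)$, its score is the counting process martingale integral
\[
D\phi(U,\bX)-\int_0^U\phi(u,\bX)\kappa(u)\,du .
\]
The variance of this score is $E\int_0^R\phi(u,\bX)^2f^*(u)\,du$. Direct calculation shows that $Bg$ has this form with $\phi_g:=g'/S^{*\prime}-g/S^*$. Put $w:=f^*H$. For a function $\phi$ of $u$ alone, let $\delta_j(\phi)$ be its distance in $L^2(w\,du)$ from $\{\phi_p:p\in\cP_j\}$. If $\bs s$ corresponds to $\bs\phi$, then $\bs\phi-\overline{\bs\phi}$ is orthogonal to all functions of $u$. Consequently,
\begin{equation}\label{eq:info}
\bs a\tp\bI_j\bs a=\bs a\tp\bs\Sigma(\bs\phi)\bs a+\delta_j(\bs a\tp\overline{\bs\phi})^2\qquad\text{for all }\bs a .
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:weibull}]
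Assumption \ref{a:reg}(ii) holds with $M=K(1+D|\log Y|)$, because $Y$ is bounded and $\Pr(T\le y)\le Ky^{\gamma^*}$. For Assumption \ref{a:reg}(iv), equality of the densities implies that, for almost every $\bx$, $S_G(y^\gamma e^{\bx\tp\bb})=S^*(y^{\gamma^*}e^{\bx\tp\bb^*})$ for all small $y$. The leading terms as $y\to0$ show that $\gamma=\gamma^*$ and that $\bX\tp(\bb-\bb^*)$ is constant. Thus $\bb=\bb^*$. Then $S_G=S^*$ near zero, so $G=G^*$.

Use the linear coordinates $(\gamma,\bb-\gamma\bb^*/\gamma^*)$; Assumption \ref{a:info} is invariant under this change. The log-hazard equals $\log\gamma-\log y+\log\Lambda_{\bth}+\log\kappa(\Lambda_{\bth})$, so the two blocks of $\bs\phi$ are
\[
\{1+\chi(u)\log u\}/\gamma^*\qquad\text{and}\qquad\chi(u)\bx .
\]
The first block depends on $u$ alone. The matrix $\bs\Sigma_W$ is positive definite because $\chi(u)\to1$ and $\mathrm{Var}(\bX\mid R\ge u)\to\mathrm{Var}(\bX)$ as $u\to0$. Also, $1-H(u)\le Ku^c$ because $E[C^{-c}]<\infty$. Put $\bs J_j:=\mathrm{diag}(j,\bs I_{d-1})$. From \eqref{eq:info}, Lemma \ref{l:info}, and the Cauchy--Schwarz inequality,
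\[
\bs J_j\bI_j\bs J_j=\mathrm{diag}\big(\mu\tau/(\gamma^*)^2,\ \bs\Sigma_W\big)+O(j^{-c}).
\]
This implies Assumption \ref{a:info}. Part (a) follows from Proposition \ref{p:main}(b) and the identity $\widehat{\bb}/\widehat\gamma-\bb^*/\gamma^*=(\widehat{\bb}-\widehat\gamma\bb^*/\gamma^*)/\widehat\gamma$.

For part (b), let $v_1,\ldots,v_k$ be the support points, and let $\cH$ be as in the previous proof. Write $\Gamma(\xi)$ for the $\gamma$-coordinate of $\xi\in\cH$. Let $\mathcal E$ be the space of solutions of $\prod_i(\partial_u+v_i)^2g=0$ with $g(0)=0$. Perturbing the weights and the locations of the support points shows that $\mathcal E\subset\cK$. Hence $\cT:=\mathrm{span}(\bs s)+B\mathcal E$ is a linear subspace of $\cH$, and $\cH=\cT\oplus\cH'$ with $\cH':=\cH\cap\cT^\perp$. The limit of $\sqrt n(\widehat\gamma-\gamma^*)$ is therefore the sum of a normal variable and the independent variable $\Gamma(\xi')$, where $\xi'$ maximizes $2Z(\xi)-\|\xi\|^2$ over $\cH'$. By Cram\'er's decomposition theorem, the sum can be normal only if $\Gamma(\xi')$ is normal or constant. It suffices to show that $0<\Pr(\Gamma(\xi')=0)<1$.

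By the Cameron--Martin theorem, for each $\zeta\in L^2$, the process $Z$ has positive probability of lying in any given uniform neighborhood of $\langle\zeta,\cdot\rangle$ on the unit ball of $\cH'$. We use two choices of $\zeta$.

Every $g\in\cK$ satisfies $\prod_i(\partial_u+v_i)^2g\ge0$, so $\cK\cap(-\cK)=\mathcal E$ and $\cH'$ contains no line. Let $\zeta:=\sum_l2^{-l}\zeta_l$, where $\{\zeta_l\}$ is dense in the unit ball of the polar cone of $\cH'$. Then $\langle\zeta,\cdot\rangle$ is strictly negative on the compact unit sphere of $\cH'$. With positive probability $Z$ is also negative there, and then $\xi'=0$.

Finally, $\Gamma$ does not vanish identically on $\cH'$. Otherwise, $\Gamma=\langle\psi,\cdot\rangle$ on all of $\cH$ for some $\psi\in\cT$. Then $\psi$ is orthogonal to $B(e^{-vu}-S^*)$ for all $v\in[0,b]$. Differentiating in $v$ shows that $\psi$ is orthogonal to every $\cN_j$. By Lemma \ref{l:info}(b), $\psi$ is then orthogonal to the score for $\gamma$, at which $\Gamma$ equals one. This is a contradiction. Now take $\zeta\in\cH'$ with $\Gamma(\zeta)\ne0$. When $Z$ is close to $\langle\zeta,\cdot\rangle$, the maximizer $\xi'$ is close to $\zeta$, so $\Pr(\Gamma(\xi')\ne0)>0$.
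\end{proof}

\begin{proof}[Proof of Proposition \ref{p:loglin}]
Assumption \ref{a:reg}(ii) holds with a constant $M$. The score $\bs s$ corresponds to $\bs\phi_L$, which is bounded and of bounded variation in $u\in[0,\tau]$, uniformly in $\bx$. By \eqref{eq:info} and Lemma \ref{l:info}(a), $\bI_j=\bs\Sigma(\bs\phi_L)+O(j^{-c})$. Assumption \ref{a:info} follows, and Proposition \ref{p:main}(b) gives the limit.
\end{proof}

\section{Auxiliary results}\label{app:aux}

Let $\cV g(u):=\int_0^ug$. Let $E_j(g)$ be the uniform distance on $[0,\tau]$ from $g$ to the polynomials of degree less than $j$, with $E_j(g):=\|g\|_\infty$ for $j\le0$. We use the following classical results \citep{meinardus67,dl93}. For $j\ge1$, the inequalities of Jackson and Bernstein state that
\begin{gather}
E_j(\cV g)\le Kj^{-1}E_{j-1}(g),\label{eq:jackson}\\
2\sigma_j\min_{[0,\tau]}|g^{(j)}|\le E_j(g)\le2\sigma_j\|g^{(j)}\|_\infty .\label{eq:bernstein}
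\end{gather}
The $j$th Chebyshev coefficient of $g$ is at most $2E_j(g)$ in modulus. If $g$ is analytic in a neighborhood of $[0,\tau]$, then $E_j(g)\le Ke^{-cj}$. A polynomial $p$ of degree $j$ satisfies Markov's inequality $\|p'\|_\infty\le2j^2\|p\|_\infty/\tau$, and $\sup_{[0,\bar\tau]}|p|\le K^j\|p\|_\infty$.

Uncensored values of $U$ have subdensity $f^*H$, and $f^*$ and $S^*$ are bounded away from zero on $[0,\bar\tau]$. Hence, when $g(0)=0$,
\begin{equation}\label{eq:Bnorm}
c\int_0^\tau(g')^2H\le\|Bg\|^2\le K\|g'\|_2^2 .
\end{equation}
By Markov's inequality, a polynomial of degree at most $j$ exceeds half of its maximum modulus on an interval of length $cj^{-2}$. On half of that interval, $H\ge cj^{-2a}$. Thus, for $j\ge2$,
\begin{equation}\label{eq:polynorm}
\|p\|_\infty+\|p'\|_\infty\le j^K\Big(\int_0^\tau(p')^2H\Big)^{1/2}\le j^K\|Bp\|\qquad(p\in\cP_j).
\end{equation}

The first lemma will let us compare sums of exponentials with polynomials. Its constant does not depend on the number or the positions of the exponents.

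\begin{lemma}\label{l:band}
For $v_1,\ldots,v_J\in[0,b]$, let $\cA:=\prod_{i=1}^J(1+v_i\cV)$. Then $(\cA g)^{(J)}=\prod_i(\partial_u+v_i)g$ for smooth $g$, and $\|\cA^{-1}g\|_2\le\|g\|_2$. Moreover, with $K$ depending only on $b$ and $\tau$,
\begin{equation}\label{eq:band}
E_j(\cA^{\pm1}g)\le\sum_{l\ge0}\frac{K^l}{l!}E_{j-l}(g)\qquad\text{for }j\ge J/2 .
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows by expanding the product. Since $\|\cV^lg\|_\infty\le\tau^l\|g\|_\infty/l!$, each factor is inverted by its Neumann series. The $L^2$ bound follows from $\int_0^\tau g\,\cV g=\frac12(\int_0^\tau g)^2\ge0$.

Both $\cA$ and $\cA^{-1}$ are power series in $\cV$ whose $l$th coefficient is at most $\binom{J+l}{l}b^l$ in modulus. For $1\le l\le j$, iterating \eqref{eq:jackson} gives $E_j(\cV^lg)\le K^lE_{j-l}(g)/\{l!\binom jl\}$, and
\[
\binom{J+l}{l}\Big/\binom jl\le\{e(J+l)/j\}^l\le(3e)^l .
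\]
For $l>j$, we have $E_j(\cV^lg)\le\tau^lE_{j-l}(g)/l!$ and $\binom{J+l}{l}\le2^{J+l}\le8^l$. Summing over $l$ proves \eqref{eq:band}.
\end{proof}

\begin{lemma}\label{l:remainder}
Let $\pi$ be a monic polynomial of degree $k\ge1$ with all roots in $[0,b]$, and put $J:=2k$. For $G\in\cG$, let $N:=\|g_G\|_\infty+\sigma_J\int\pi^2dG^*$. With $K$ depending only on $b$ and $\tau$:

(a) if $G$ has at most $k$ support points, then $\sigma_J\eta_k\le K\|g_G\|_\infty$;

(b) for every $G\in\cG$ and $j\ge J$, $E_j(g_G)\le K2^{J-j}N$.
\end{lemma}

\begin{proof}
Form $\cA$ from the roots of $\pi$, each taken twice. Then $(\cA S_G)^{(J)}(u)=\int\pi(v)^2e^{-vu}dG(v)$. By \eqref{eq:bernstein},
\[
2e^{-b\tau}\sigma_J\int\pi^2dG\le E_J(\cA S_G)\le2\sigma_J\int\pi^2dG,
\]
and the same holds for $G^*$. By \eqref{eq:band}, $E_j(\cA g_G)\le K\|g_G\|_\infty$ for $j\ge J/2$. The triangle inequality now gives
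\[
\sigma_J\int\pi^2dG\le KN,\qquad \sigma_J\int\pi^2dG^*\le K\Big(\|g_G\|_\infty+\sigma_J\int\pi^2dG\Big).
\]
Choosing $\pi$ to vanish on the support of $G$ proves part (a).

For part (b), put $r:=(2+b\tau)^2$. We claim that $E_j(\cA g_G)\le Kr^{J-j}N$ for every integer $j$. For $J/2\le j\le J$, this was shown above. For $j<J/2$, it follows from $\|\cA g_G\|_\infty\le(1+b\tau)^J\|g_G\|_\infty$. For $j>J$, \eqref{eq:bernstein} gives
\[
E_j(\cA g_G)\le2\sigma_jb^{j-J}\int\pi^2d(G+G^*)\le K\frac{(b\tau/4)^{j-J}}{(j-J)!}N\le Kr^{J-j}N .
\]
Applying \eqref{eq:band} to $g_G=\cA^{-1}(\cA g_G)$ yields $E_j(g_G)\le Ke^{Kr}r^{J-j}N$ for $j\ge J$.
\end{proof}

For the next lemma, define $\rho(\bth,G):=\|\bD\|+\max_{0\le r\le2}\sup_{[0,\bar\tau]}|g_G^{(r)}|$ and $\cO_n:=\{(\bth,G):\rho(\bth,G)\le n^{-2/5}\}$.

\begin{lemma}\label{l:quad}
Let Assumptions \ref{a:reg} and \ref{a:info} hold.

(a) For every $\epsilon\in(0,1)$, $\rho\le K_\epsilon(\|\xi\|/\sqrt n)^{1-\epsilon}$ on $\Theta\times\cG$. In particular, for large $n$, $\|\xi(\bth,G)\|\le n^{1/20}$ implies $(\bth,G)\in\cO_n$.

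(b) $\sup_{\cO_n}|2\{L_n(\bth,G)-L_n^*\}-Q_n(\xi(\bth,G))|=o_p(1)$.

(c) With probability approaching one, every $(\bth,G)$ with $L_n(\bth,G)\ge L_n^*-n^{1/10}$ belongs to $\cO_n$.
\end{lemma}

\begin{proof}
Since $\rho$ is bounded, it suffices for part (a) to show $\rho\le K_\epsilon z^{1-\epsilon}$ whenever $z>0$ is small and $\|\xi\|/\sqrt n\le z$. The Taylor polynomial $p\in\cP_j$ of $g_G$ approximates $g_G$ and its first two derivatives within $K^j/j!$ on $[0,\bar\tau]$. Choose $j=o(\log(1/z))$ so that this error is at most $z$. Then $\|\bD\tp\bs s+Bp\|\le Kz$. Assumption \ref{a:info} gives $\|\bD\|\le j^Kz$, and \eqref{eq:polynorm} then gives $\|p\|_\infty\le j^Kz$. Hence $\rho\le K^jz\le K_\epsilon z^{1-\epsilon}$.

Put $x:=\ell(\bth,G)-\ell(\bth^*,G^*)$. For $\rho\le\rho_0$ with $\rho_0$ small, Taylor's theorem gives
\[
|x|\le KM\rho,\qquad|x-\xi/\sqrt n|\le KM\rho^2 .
\]
The censoring terms cancel in the likelihood ratio, so $Ee^x=1$. Expanding the exponential and using $Ee^{cM}<\infty$, we obtain
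\begin{equation}\label{eq:kl}
Ex=-\|\xi\|^2/(2n)+O(\rho^3).
\end{equation}
Rounding the first $O(\log(1/\epsilon))$ moments of $G$ shows that $\{S_G\}$ has $\epsilon$-entropy $O(\log^2(1/\epsilon))$ in $C^2[0,\bar\tau]$. On $\{\rho\le\rho_0\}$, both $x$ and $\xi/\sqrt n$ are Lipschitz in $(\bth,S_G)$ with constant $KM$. Their $L^2$ bracketing entropies therefore have the same order. The expected supremum of $|\nu_n|$ over a class is bounded by a constant times the bracketing integral up to the norm of the envelope \citep[Corollary 19.35]{vdv98}. Thus, for $z\le\rho_0$,
\begin{equation}\label{eq:maximal}
E\sup_{\rho\le z}|\nu_nx|\le Kz\log(1/z),\qquad E\sup_{\rho\le z}|\nu_n(x-\xi/\sqrt n)|\le Kz^2\log(1/z).
\end{equation}
Since $L_n-L_n^*=\sqrt n\,\nu_nx+nEx$, part (b) follows from \eqref{eq:kl} and \eqref{eq:maximal} with $z=n^{-2/5}$.

For part (c), note that $\Theta\times\cG$ is compact when $\cG$ has the weak topology, and that $\rho$ is continuous. The function $x$ is upper semicontinuous and at most $KM$, and $Ex<0$ except at the true value. By Wald's argument \citep[Theorem 5.14]{vdv98}, $\sup_{\rho\ge\rho_0}(L_n-L_n^*)\le-cn$ with probability approaching one. For $\rho\le\rho_0$ with $\rho_0$ small, part (a) and \eqref{eq:kl} give $Ex\le-c\rho^{2.1}$. If $z\ge n^{-2/5}$, then $nz^{2.1}\ge n^{0.16}$. By \eqref{eq:maximal}, the probability that $L_n\ge L_n^*-n^{1/10}$ somewhere on $\{z/2<\rho\le z\}$ is therefore at most $Kn^{-1/2}z^{-1.1}\log(1/z)$. The sum of these bounds over $z=2^{-l}\rho_0\ge n^{-2/5}$ is $O(n^{-0.06}\log n)$.
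\end{proof}

Part (a) of the next lemma says that moments of order above $m_+$ are negligible. Part (b) says that moments of order up to $m_-$ can be moved freely.

\begin{lemma}\label{l:local}
Under the conditions of Proposition \ref{p:main}, the following hold for large $n$.

(a) Uniformly over $\Theta\times\cG$,
\[
\sqrt n\|g_G\|_\infty\le m^K(1+\|\xi\|),\quad\|\xi-\xi^+\|\le\varrho(1+\|\xi\|),\quad|\nu_n(\xi-\xi^+)|\le O_p(\varrho)(1+\|\xi\|).
\]

(b) Fix $A$. For every $G_0\in\cG$ and $p\in\cP_{m_-}$ with $\sqrt n\|Bg_{G_0}\|\le m^A$ and $\sqrt n\|Bp\|\le m^A$, there is $G\in\cG$ with $\sqrt n\|B(g_G-g_{G_0}-p)\|\le\varrho$. The sequence $\varrho$ does not depend on $(G_0,p)$.
\end{lemma}

\begin{proof}
Put $N:=1+\sqrt n\|g_G\|_\infty$. Apply Lemma \ref{l:remainder}(b) with the polynomial that attains $\eta_{m/2}$. By the definition of $m$,
\[
\sqrt n|c_j(G)|\le K2^{m-j}N\qquad(j\ge m).
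\]
Also, $\|B\{T_j-T_j(0)\}\|\le Kj^2$, and $\sum_{j>m_+}j^22^{m-j}\le\varrho$. Hence
\[
\sqrt n\|g_G-p_G\|_\infty+\|\xi-\xi^+\|\le\varrho N,\qquad
|\nu_n(\xi-\xi^+)|\le KN\sum_{j>m_+}2^{m-j}|\nu_nB\{T_j-T_j(0)\}| ,
\]
and the last sum has expectation at most $\varrho$. Assumption \ref{a:info} gives $\sqrt n\|\bD\|\le m^K\|\xi^+\|$, so $\sqrt n\|p_G\|_\infty\le m^K\|\xi^+\|$ by \eqref{eq:polynorm}. Therefore $N\le1+m^K\|\xi\|+\varrho N$, which proves part (a).

For part (b), choose $G\in\cG$ to minimize $\|Bh\|$, where $h:=g_{G_0}+p-g_G$. Because $G_0$ is feasible, $\|Bh\|\le\|Bp\|$. Thus $\sqrt n\|Bg_G\|\le3m^A$, and part (a) gives $\sqrt n\|g_G\|_\infty\le m^{A'}$ for some fixed integer $A'$.

We first show that $G$ has many support points. Since $\eta_{k+1}\le b^2\eta_k$, we have $\sigma_{2k}\eta_k\ge ck^2\sigma_{2k+2}\eta_{k+1}$. Also, $\sigma_{2k}\eta_k>n^{-1/2}$ at $k=m/2-1$. At $k=m/2-A'-2$, it follows that $\sigma_{2k}\eta_k\ge n^{-1/2}(cm^2)^{A'+1}$. By Lemma \ref{l:remainder}(a), $G$ has more than $m/2-A'-2$ support points. We may therefore select $k':=m/2-A'-3$ distinct support points $v_1,\ldots,v_{k'}$ in $(0,b)$.

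Define $\Phi(v):=\langle Bh,B(e^{-vu}-S_G)\rangle$. Moving $G$ toward a point mass shows that $\Phi\le0$ on $[0,b]$, while $\int\Phi\,dG=0$. Hence $\Phi(v_i)=\Phi'(v_i)=0$ for each $i$. It follows that $\langle Bh,Bq\rangle=0$ whenever $q(0)=0$ and $q$ lies in the span of the functions $e^{-v_iu}$ and $ue^{-v_iu}$.

We now construct such a $q$ close to $p$. Form $\cA$ from the $v_i$, each taken twice, and put $J:=2k'$. Let $q_1$ be the best uniform approximation to $\cA p'$ of degree less than $J-1$, and define $q:=\cV\cA^{-1}q_1$. Then $q(0)=0$ and $(\cA q)^{(J)}=(\cV q_1)^{(J)}=0$. By Lemma \ref{l:band}, $q$ lies in the required span. Since $p'$ has degree less than $m_-$, Lemma \ref{l:band} and \eqref{eq:polynorm} give
\[
\|p'-q'\|_2\le\|\cA p'-q_1\|_2\le\sqrt\tau\sum_{l\ge J-m_-}\frac{K^l}{l!}\|p'\|_\infty\le\varrho\|Bp\|,
\]
because $J-m_-=\omega-2A'-6$. Finally, by \eqref{eq:Bnorm},
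\[
\|Bh\|^2=\int\Phi\,dG_0+\langle Bh,Bp\rangle\le\langle Bh,B(p-q)\rangle\le\varrho\|Bh\|\,\|Bp\| .
\]
Hence $\sqrt n\|Bh\|\le\varrho$.
\end{proof}

\begin{lemma}\label{l:info}
Let Assumption \ref{a:reg} hold.

(a) If $\phi(u,\bx)$ is bounded and of bounded variation in $u\in[0,\tau]$, uniformly in $\bx$, then $\delta_j(\overline\phi)=O(j^{-c})$.

(b) If $1-H(u)\le Ku^c$, then $\delta_j(1+\chi\log u)^2=\mu\tau j^{-2}\{1+O(j^{-c})\}$.
\end{lemma}

\begin{proof}
Let $\bar\delta_j(\phi)$ be the distance in $L^2(w\,du)$ from $\phi$ to the polynomials of degree less than $j$, and put $l:=\lceil(\log j)^2\rceil$. We first show that, for fixed $\phi$ and every $A$,
\begin{equation}\label{eq:sandwich}
\bar\delta_{j+l}(\phi)-O(j^{-A})\le\delta_j(\phi)\le\bar\delta_{j-l}(\phi)+O(j^{-A}).
\end{equation}
If $\phi_p$ attains $\delta_j(\phi)$, then $\|Bp\|\le K$, so $\|p\|_\infty+\|p'\|_\infty\le j^K$. Approximating the analytic functions $1/S^{*\prime}$ and $1/S^*$ by polynomials of degree less than $l$ gives the first inequality. If $q$ attains $\bar\delta_{j-l}(\phi)$, then $\|q\|_\infty\le j^K$ by \eqref{eq:polynorm} applied to $\cV q$. We have $q=\phi_g$ for $g:=-S^*\cV(\kappa q)$, and $g'=f^*\{\cV(\kappa q)-q\}$. Approximating $f^*$ and $\kappa$ by polynomials of degree at most $l/3$ produces $p\in\cP_j$ with $\|g'-p'\|_\infty=O(j^{-A})$. This gives the second inequality. By \eqref{eq:sandwich}, it suffices to prove both parts for $\bar\delta_j$.

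For part (a), $\overline\phi$ is bounded and $H\overline\phi$ has bounded variation. By Assumption \ref{a:reg}(iii), the variation of $\overline\phi$ on $[0,\tau-\epsilon]$ is at most $K\epsilon^{-2a}$. Making $\overline\phi$ constant beyond $\tau-\epsilon$ changes it by at most $K\epsilon^{1/2}$ in $L^2$. A unit step is within $Kj^{-1/3}$ in $L^2$ of a polynomial of degree less than $j$: replace it with a ramp of width $j^{-2/3}$ and use \eqref{eq:jackson}. A function of bounded variation is a signed mixture of steps, so $\bar\delta_j(\overline\phi)\le K(\epsilon^{1/2}+\epsilon^{-2a}j^{-1/3})$. Taking $\epsilon$ to be a small negative power of $j$ proves part (a).

For part (b), let $P_i$ be the Legendre polynomial of degree $i$, evaluated at $1-2u/\tau$. For $i\ge1$, we have $\int_0^\tau P_i^2\,du=\tau/(2i+1)$ and $\int_0^\tau P_i\log u\,du=-\tau/\{i(i+1)\}$. The residual from the unweighted projection of $\log u$ on the polynomials of degree less than $j$ therefore satisfies
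\[
e_j=-\sum_{i\ge j}\frac{2i+1}{i(i+1)}P_i,\qquad\|e_j\|_2^2=\tau\sum_{i\ge j}\Big\{\frac1{i^2}-\frac1{(i+1)^2}\Big\}=\frac{\tau}{j^2}.
\]
The three-term recurrence gives
\[
\frac{2u}{\tau}e_j=\frac{P_{j-1}-P_j}{j+1}-\sum_{i\ge j}\frac{2(P_i-P_{i+1})}{i(i+2)},
\]
so $\|ue_j\|_2=O(j^{-3/2})$. This has two consequences. By H\"older's inequality, $\int u^\epsilon e_j^2=O(j^{-2-\epsilon/2})$ for $0<\epsilon\le2$. Also, the product of $u\log u$ with any function analytic near $[0,\tau]$ is within $O(j^{-3/2})$ in $L^2$ of a polynomial of degree less than $j$. Since $\chi(0)=1$, it remains to evaluate $\bar\delta_j(\log u)$.

We have $|w(u)-\mu|\le Ku^c$, and hence
\[
\bar\delta_j(\log u)^2\le\int e_j^2w=\mu\tau j^{-2}\{1+O(j^{-c})\}.
\]
For the lower bound, fix an integer $r\ge a/2$ and put $q(u):=(1-u/\tau)^r$. Then $q^2/w\le(1+Ku^c)/\mu$ on $[0,\tau)$. If $p$ has degree less than $j$, then $pq$ is orthogonal to $e_{j+r}$. Using the second consequence above for $(q-1)\log u$, we obtain
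\[
\int(\log u-p)\,q\,e_{j+r}=\int e_{j+r}^2+\int(q-1)(\log u)\,e_{j+r}=\tau j^{-2}+O(j^{-5/2}).
\]
By the Cauchy--Schwarz inequality, the square of the left side is at most
\[
\int(\log u-p)^2w\cdot\int e_{j+r}^2q^2/w\le\int(\log u-p)^2w\cdot\frac{\tau}{\mu j^2}\{1+O(j^{-c})\}.
\]
Minimizing over $p$ gives the matching lower bound.
\end{proof}

\end{appendices}
\end{document}
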